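# A sharp pressure criterion for blenders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Barrientos, Ki and Raibekas construct blenders of any central dimension from a covering property. We replace the covering property by positivity of the pressure of the central Jacobian. Under this condition a hyperbolic basic set is a blender outside a closed set of maps of infinite codimension. If the pressure is negative, it is never a blender. The theorem applies to diffeomorphisms and endomorphisms, in every class $C^r$ with $1\le r\le\infty$, and in the volume-preserving and symplectic categories. It proves a conjecture of Berger and gives a criterion for stabilizing heterodimensional cycles of any co-index.

## 1. Results

### 1.1 Statements

Let $f$ be a $C^1$ map of a Riemannian $d$-manifold $M$. Let $K=f(K)$ be a *basic set*: compact, transitive, locally maximal and hyperbolic, with $f$ a local diffeomorphism near $K$. Let $\hat f$ be the shift on the space $\hat K$ of full orbits in $K$.

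Assume that over $\hat K$ there is a continuous invariant splitting $E^u\oplus E^c\oplus E^{ss}$, of dimensions $d_u$, $c\ge1$ and $s\ge0$, such that for some continuous Euclidean norms
$$\|(Df|E^u)^{-1}\|,\quad \|Df|E^c\|,\quad \|Df|E^{ss}\|\,\|(Df|E^c)^{-1}\|\ \le\ \lambda<1 .$$
Thus $E^c\oplus E^{ss}$ is a dominated splitting of the stable bundle, written in adapted norms [G]. One may always take $s=0$. No conformality or further splitting of $E^c$ is assumed. The *central pressure* is
$$P(f)=\sup_\mu\Big(h(\mu)+\int\log|\det Df|E^c|\,d\mu\Big),$$
where $\mu$ ranges over the invariant probability measures on $\hat K$.

Fix a small compact isolating neighbourhood $\Omega$ of $K$. For $g$ that is $C^1$-close to $f$, the set and its splitting have continuations, and $P(g)$ is continuous in $g$. Let $W^u_{loc}(K_g)$ be the set of points that have a backward $g$-orbit in $\Omega$. By shadowing, these points lie on local unstable manifolds of $K_g$.

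**Definition.** $K_g$ is a *$c$-blender* if there is a nonempty $C^1$-open set of embedded closed $s$-discs, each of which meets $W^u_{loc}(K_{g'})$ for all $g'$ in a fixed $C^1$-neighbourhood of $g$.

For $s=0$, this says that the local unstable set robustly contains an open set.

**Theorem 1.** *Suppose $P(f)\ne0$. Let $\mathcal U$ be a $C^1$-open neighbourhood of $f$ on which the continuations exist and $P$ keeps its sign.*

**(a)** *Let $P(f)>0$. For every $n\ge0$ and every $C^1$ family $(f_\tau)_{\tau\in[0,1]^n}$ in $\mathcal U$, there is a smooth family of diffeomorphisms $H_\tau$, arbitrarily $C^\infty$-close to the identity jointly in all variables, such that $K_{f_\tau\circ H_\tau}$ is a $c$-blender for **every** $\tau$. The $H_\tau$ can be chosen to preserve a given smooth volume or symplectic form.*

**(b)** *Let $P(f)<0$. For every $g\in\mathcal U$, the set $W^u_{loc}(K_g)$ has zero $(d-s)$-dimensional Hausdorff measure, and $K_g$ is not a $c$-blender.*

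In case (a), the maps for which $K_g$ is not a blender form a closed subset of $\mathcal U$. For every $n$ and $1\le r\le\infty$, this subset is avoided by an open and dense set of $n$-parameter $C^r$ families. This is what we mean by *infinite codimension*. Exceptions are unavoidable. For instance, $(t,x)\mapsto(2t,0.9x)$ on $S^1\times\mathbb R$ has $P>0$, and its unstable set is a circle.

**Corollary 2.** *Suppose that $h_{top}(f|K)>\dim E^s\cdot|\log m(Df)|$, where $m(Df)$ is the minimum of $\|Df(v)\|$ over unit stable vectors. Then, for all $g$ near $f$ outside a closed set of infinite codimension, $W^u_{loc}(K_g)$ contains an open set $C^1$-robustly.*

Indeed, with $s=0$ we have $P(f)\ge h_{top}(f|K)+c\log m(Df)>0$. This is Berger's conjecture [Bi, Conjecture A], with basic sets and infinite codimension understood as above.

The next two theorems concern the settings of the blender theorem and the cycle theorem of [BKR]. The symbolic terminology is recalled in §8.

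**Theorem 3.** *Let $\Phi$ be a one-step symbolic skew product whose fibre maps $\phi_i$ are $C^1$ diffeomorphisms of $\mathbb R^c$. Suppose that $\phi_i(\overline{\mathsf D})\subset\mathsf D$ for a bounded open set $\mathsf D$, and that the lower and upper Lipschitz constants of the $\phi_i$ on $\overline{\mathsf D}$ lie in $(\lambda_-,\lambda_+)$, where $\nu^\alpha<\lambda_-<\lambda_+<1$.*

*If the central pressure is positive, then $\Phi$ is a limit in $\mathcal S^{1,\alpha}$ of maps having a symbolic $cs$-blender-horseshoe. If it is negative, $\Phi$ has no such blender.*

For affine maps, positive pressure means simply $\sum_i|\det D\phi_i|>1$. The $\phi_i$ may even all coincide.

**Theorem 4.** *Let $f$ be a $C^r$ diffeomorphism, $1\le r\le\infty$, with $P(f)>0$. Suppose that $K$ forms a heterodimensional cycle with a transitive hyperbolic set $K'$ of stable index $s$, so that the co-index is $c$. Then $f$ is a $C^r$-limit of diffeomorphisms having a $C^1$-robust cycle between the continuations of $K$ and $K'$.*

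### 1.2 Previous results and what is new

Blenders were introduced by Bonatti and Díaz [BD1]. The best previous existence criteria known to me are the following.

- Nassiri–Pujals [NP] and Barrientos–Ki–Raibekas [BKR] treat every $c$, assuming the covering property $\overline B\subset\bigcup_i\phi_i(B)$.
- Moreira–Silva [MS] prove density of blenders among horseshoes of diffeomorphisms with upper stable dimension greater than one. This is the case $c=1$.
- Avila–Crovisier–Wilkinson [ACW, Theorem C] treat every $c$, for affine horseshoes with constant linear part whose entropy almost attains the bound in Ruelle's inequality.
- Moreira [M, §2.4] announces, as work in progress with Silva, density of $c$-blenders for horseshoes of affinity dimension greater than $c$ that have strong stable foliations of all codimensions $1,\dots,c$. He also reports that such foliations can be created on subhorseshoes. I know of no published proof of this announcement.
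- Biebler [Bi] proves a measurable version of Berger's conjecture in dimension two. He obtains positive measure, rather than interior, for prevalent perturbations.

Theorem 1 gives the exact threshold in every dimension. It goes beyond the announcement in [M] by treating non-invertible maps, all members of a family simultaneously, and conservative and symplectic perturbations. The borderline case $P=0$ is not treated.

Robust cycles are known to arise from cycles of co-index one [BD2, LT] and from certain cycles of co-index two [BDKLP]. For arbitrary co-index, [BKR] constructs examples near $F\times\mathrm{id}$. Theorem 4 stabilizes every cycle that satisfies the pressure condition.

### 1.3 Method

We find a recurrent set of discs by a random perturbation and a union bound. This strategy is due to Moreira–Yoccoz [MY] and was brought to blenders in [MS]. Independent random translations of non-conformal systems were used in [JPS].

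Here we use three layers of random translations, carried by disjoint alphabets. Two layers spread the unstable set over sets of controlled measure. The third turns measure into covering. Independent repetitions make the failure probability smaller than any exponential, which is enough to handle all discs and all parameters at once.

We use standard hyperbolic theory and the variational principle without further comment.

## 2. Discs and their pull-backs

Write $z=(z^u,z^c,z^s)\in\mathbb R^{d_u}\times\mathbb R^c\times\mathbb R^s$, with the maximum of the three Euclidean norms. Put $z^{uc}=(z^u,z^c)$ and $z^{cs}=(z^c,z^s)$. In $\mathbb R^c$, let $|Y|$ denote Lebesgue measure and $B_\rho$ the closed ball of radius $\rho$ about $0$. Fix $\Gamma\ge2$ and put $\lambda_1=(1+\lambda)/2$.

A *step* is a $C^1$ map $G$ of $\mathbb R^d$ together with a matrix $L=\operatorname{diag}(L^u,L^c,L^s)$ such that
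$$\|L^{\pm1}\|\le\Gamma,\qquad \|(L^u)^{-1}\|,\ \|L^c\|,\ \|L^s\|\,\|(L^c)^{-1}\|\le\lambda,$$
and $G-L$ has supremum norm and Lipschitz constant at most $\theta^2$. For $\theta$ small in terms of $\lambda$ and $\Gamma$, steps are diffeomorphisms with the following usual properties. Here $\Delta$ denotes the difference of two points.

- The $u$-cone $|\Delta^{cs}|\le\theta|\Delta^u|$ and the $cu$-cone $|\Delta^s|\le\theta|\Delta^{uc}|$ are forward invariant. Differences in the $u$-cone are expanded by at least $\lambda_1^{-1}$.
- The $s$-cone $|\Delta^u|\le\theta|\Delta^{cs}|$ and the $ss$-cone $|\Delta^{uc}|\le\theta|\Delta^s|$ are backward invariant. Differences in the $s$-cone are expanded by at least $\lambda_1^{-1}$ under $G^{-1}$.
- For $R\ge1$, the sets $\{|z^c|\le R\}$ and $\{|z^s|\le R\}$ are forward invariant, and $\{|z^u|\le R\}$ is backward invariant.

A *disc* $D$ is the graph of a $\theta$-Lipschitz map $\gamma:\mathbb R^s\to\mathbb R^{d_u}\times\mathbb R^c$ with $|\gamma^u(0)|\le1$. When $s=0$ it is a point. Its *centre* is $(\gamma(0),0)$ and its *position* is $x(D)=\gamma^c(0)$. Put
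$$d(D,D')=\sup_{|y|\le1}|\gamma(y)-\gamma'(y)|.$$
Let $D+t$ be the translate of $D$ by $t\in\mathbb R^c$, and let $D_0$ be the graph of $0$. By the graph transform, the preimage of a disc under a step is a disc. For a sequence of steps $\mathbf G=(G_1,\dots,G_n)$, put
$$\mathbf G^*D=(G_n\circ\dots\circ G_1)^{-1}D,\qquad J(\mathbf G)=\prod_i|\det L_i^c|.$$

**Lemma 2.1.** *There are $C_0\ge4$ and $\kappa\in(0,1)$, depending only on $\lambda$ and $\Gamma$, such that for every $\varepsilon>0$ the following hold when $\theta$ is small enough.*

**(a)** *The map $X(t)=x(\mathbf G^*(D+t))$ is a homeomorphism of $\mathbb R^c$, and $X^{-1}$ is $2\lambda_1^n$-Lipschitz. For Borel sets $Y$,*
$$e^{-\varepsilon n}J(\mathbf G)|Y|\le|X^{-1}Y|\le e^{\varepsilon n}J(\mathbf G)|Y|.$$

**(b)** *If $\lambda^n\le1/6$ and $|x(\mathbf G^*D)|\le3$, then $|x(D)|\le1$.*

**(c)** $d(\mathbf G^*D,\mathbf G'^*D')\le C_0^n\big(d(D,D')+\max_i\|G_i-G_i'\|_\infty\big)$.

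**(d)** *If $x(\mathbf G^*D)=x(\mathbf G^*D')$, then $d(\mathbf G^*D,\mathbf G^*D')\le C_0\kappa^n$.*

*Proof.* (a) The case $n=0$ is trivial. Let $z_i(t)$ be the forward orbit of the centre of $\mathbf G^*(D+t)$, and put $\Delta_i=z_i(t)-z_i(t')$. Then $\Delta_0$ is in the $cu$-cone and $\Delta_n$ is in the $s$-cone. Hence every $\Delta_i$ is in both cones, so $|\Delta_i^u|,|\Delta_i^s|\le\theta|\Delta_i^c|$. It follows that
$$|\Delta_i^c-L_i^c\Delta_{i-1}^c|\le\theta^2|\Delta_{i-1}^c|,\qquad |t-t'-\Delta_n^c|\le\theta^2|\Delta_n^c|.$$
Each map $t\mapsto z_i^c(t)$ is therefore bi-Lipschitz, and hence onto. The map $X^{-1}$ is the composition $z_0^c\mapsto\dots\mapsto z_n^c\mapsto t$. Each factor is $L_i^c$ (or the identity, for the last one) composed with a map that differs from the identity by a $\Gamma\theta^2$-Lipschitz map. Both estimates follow.

(b) The orbit of the centre satisfies $|z_n^c|\le3\lambda^n+\theta^2/(1-\lambda)$ and $|z_n^s|\le1$. Also $|x(D)-z_n^c|\le\theta$.

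(c) Consider one step, and put $b=\|G-G'\|_\infty$. Take $z\in G^{-1}D$ and $z'\in G'^{-1}D'$ with the same $s$-coordinate, of norm at most $1$. For $\Delta=Gz-G'z'$ we have
$$(\Gamma^{-1}-\theta^2)|z-z'|-b\le|\Delta^{uc}|\le d(D,D')+\theta|\Delta^s|,\qquad|\Delta^s|\le\theta^2|z-z'|+b.$$
So $|z-z'|\le2\Gamma(d(D,D')+2b)$. Iterate, taking $C_0\ge5\Gamma$.

(d) Let $z_i,z_i'$ be the orbits of the two centres. Their difference is in the $u$-cone and $|z_n-z_n'|\le3$. Hence $|z_j-z_j'|\le3\lambda_1^{n-j}$.

Let $\zeta_i,\zeta_i'$ be the orbits of the points of the two pulled-back discs over a common $y$ with $|y|\le1$. Put $b_i=\|(L_i^c)^{-1}\|^{-1}$. The $ss$-cone and the $cu$-cone give, respectively,
$$|\zeta_j-z_j|,\ |\zeta_j'-z_j'|\le\prod_{i\le j}(\lambda b_i+\theta^2),\qquad |\zeta_j-\zeta_j'|\ge|\zeta_0-\zeta_0'|\prod_{i\le j}(b_i-\theta^2).$$
Therefore $|\zeta_0-\zeta_0'|\le2\lambda_1^j+3(2\Gamma)^j\lambda_1^{n-j}$. Take $j$ to be the integer part of a small multiple of $n$, depending only on $\lambda$ and $\Gamma$. ∎

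## 3. Constants, letters and charts

Theorem 1(a) reduces to the following local statement.

**Proposition 3.1.** *Let $P(f)>0$ and let $r\ge1$ be an integer. There is a $C^1$-open neighbourhood $\mathcal N$ of $f$ such that the conclusion of Theorem 1(a) holds for families in $\mathcal N$, with $H_\tau$ arbitrarily $C^r$-close to the identity.*

Indeed, a given $C^\infty$-neighbourhood of the identity involves only finitely many derivatives. Divide the parameter cube into closed subcubes, each mapped into one neighbourhood given by the proposition, and treat them in turn. At each stage take the perturbation small enough to preserve these inclusions and the blender property on the earlier subcubes. Both are open conditions.

Sections 3–6 prove Proposition 3.1.

### 3.1 Constants

Choose an ergodic measure $\mu$ with
$$h:=h(\mu)>\chi:=-\int\log|\det Df|E^c|\,d\mu>0,$$
and put $\beta=(h-\chi)/2$. Let $\Gamma$ bound $\|Df^{\pm1}\|$ in the adapted norms, and also the local Lipschitz constants near $K$ of all maps close to $f$.

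There will be one large integer parameter $m$. Put
$$J=e^{-\chi m},\qquad\delta=(e\Gamma^2)^{-(r+2)m},\qquad A=e^mJ^{-1}\delta^{-c}.$$
Choose positive integers $k_0,k_1,\ell,k_2,N$, and define three radii, in the following order:
$$\begin{aligned}
&e^{\beta k_0m}\ge e^{2m}A^3,\quad k_0\ge2;\\
&\lambda_1^{k_1m}\le e^{-m}\delta^{k_0},&&\rho_0=e^{-m}C_0^{-(k_0+k_1)m};\\
&\kappa^{\ell m}\le e^{-m}\rho_0,\quad\ell>k_0,&&\rho_1=e^{-m}C_0^{-\ell m}\rho_0;\\
&e^{\beta k_2m}J^\ell\rho_1^c\ge e^m,\quad k:=k_0+k_1+k_2+\ell,\qquad&&\rho_2=e^{-m}C_0^{-km}\rho_1;\\
&\kappa^{Nm}\le e^{-m}\rho_2,\quad N\ge\ell.
\end{aligned}$$
Taking $m$-th roots shows that these integers can be chosen independently of $m$. Only now put
$$\varepsilon=\min\{\beta/2,\ 1/(40k)\},\qquad S=e^{2\varepsilon m},$$
so that $S^{20k}\le e^m$, and fix $\theta$ as in Lemma 2.1.

Constants written $C$ or $O(1)$ do not depend on $m$. Inequalities are asserted for large $m$.

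### 3.2 Letters

An *$\varepsilon_1$-chain* is a sequence in $\hat K$ with $d(\hat f\hat x_i,\hat x_{i+1})<\varepsilon_1$. Two sequences are *$\sigma$-close* if their projections to $M$ are at distance at most $\sigma$ at every time.

Fix a periodic point $p\in K$, with orbit $\mathcal O$. Since $h>0$, there is a full orbit $(q_i)$ in $K$, homoclinic to $\mathcal O$, with $q_0\notin\mathcal O$. Shift the indices so that $q_i\ne q_0$ for $i>0$. Write $\hat p$ and $\hat q_i$ for the corresponding points of $\hat K$. We take $\sigma$ so small that $\mathcal O$ and all points $q_i\neq q_0$ are at distance greater than $\sigma$ from $q_0$.

**Lemma 3.2.** *For all small $\sigma>0$ and every $\varepsilon_1>0$, there are arbitrarily large integers $m'$ and $m>2m'$, and a set $\mathcal A$ of $\varepsilon_1$-chains $(\hat x_0,\dots,\hat x_m)$, called letters, with the following properties.*

1. *We have $e^{(h-\varepsilon)m}\le\#\mathcal A\le e^{hm}$. Distinct letters are not $\sigma$-close.*
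2. *For each letter, $\sum_{i<m}\log|\det Df|E^c(\hat x_i)|$ is within $\varepsilon m$ of $-\chi m$.*
3. *Each letter begins with $\hat q_0,\dots,\hat q_{m'}$ and ends with $\hat q_{-m'},\dots,\hat q_0$.*
4. *In a concatenation of letters, any block that is $\sigma$-close to the marker $(q_{-m'},\dots,q_{m'})$ is centred at a junction of letters.*

*Proof.* Fix $b>0$ small compared with $\varepsilon$. The projection of $\mu$ to $K$ has entropy $h>0$, so it gives $\mathcal O$ measure zero. Choose $\sigma_1$ such that the $2\sigma_1$-neighbourhood of $\mathcal O$ has measure less than $b/4$.

The Brin–Katok formula [BK] says that, for almost every point, the lower exponential decay rate of the measure of its $(n,\sigma)$-Bowen ball tends to $h$ as $\sigma\to0$. Combine it with Birkhoff's theorem. For small $\sigma<\sigma_1$ and large $n$, we obtain at least $e^{(h-\varepsilon/2)n}$ orbit segments of length $n$ such that:

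- no two are $\sigma$-close;
- each has logarithmic central Jacobian within $\varepsilon n/2$ of $-\chi n$;
- each visits the $2\sigma_1$-neighbourhood of $\mathcal O$ at most $bn/2$ times.

Put $m'=\lfloor bn\rfloor$. By transitivity, any two points of $\hat K$ are joined by an $\varepsilon_1$-chain of bounded length. Join $\hat q_{m'}$ to the start of each segment and its end to $\hat q_{-m'}$, and call the result a *body*. Keep a fixed proportion of the segments, for which the two connecting lengths are the same. Attach the two half-markers. Then $m=(1+2b)n+O(1)$, and (1)–(3) hold after discarding any surplus letters.

For (4), note that all but $O(1)$ entries of the marker are within $\sigma_1$ of $\mathcal O$. If the centre of the block lay in a body, that body would have at least $m'-O(1)$ entries within $2\sigma_1$ of $\mathcal O$. It has at most $bn/2+O(1)$ such entries, so this is impossible.

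Thus the centre is the entry $q_j$ of the marker at some junction, with $|j|\le m'$. Comparing the two sequences at the centre gives $q_j=q_0$. Comparing them at the junction gives $q_{-j}=q_0$. Hence $j\le0$ and $-j\le0$. ∎

The *tail* is the chain $\hat q_0,\dots,\hat q_{m'}$, followed by at least $(k_0+1)m$ steps along the periodic orbit, ending at $\hat p$. Only its first entry is within $\sigma$ of $q_0$. So (4) also holds for a concatenation followed by the tail, with the start of the tail counted as a junction.

### 3.3 Charts

Take a finite smooth atlas near $K$ in which the given volume or symplectic form, if any, has constant coefficients. Fix $\sigma$ so small that each ball of radius $2\sigma$ centred in $K$ lies in $\Omega$ and in one chart.

For $\hat x\in\hat K$, compose such a chart with an affine map to obtain a chart $\Psi_{\hat x}$ centred at the projection of $\hat x$. We require $D\Psi_{\hat x}(0)$ to be $\rho$ times an isometry from each factor onto the corresponding bundle.

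Choose $\rho$ small, and then $\varepsilon_1$ and $\mathcal N$ small. Then $\Psi_{\hat x}(\{|z|\le5\})$ has diameter less than $\sigma/10$. Moreover, for each transition $(\hat x,\hat y)$ of a chain and each $g\in\mathcal N$, the map $\Psi_{\hat y}^{-1}g\Psi_{\hat x}$ is as $C^1$-close as we wish, on $\{|z|\le5\}$, to a block-diagonal matrix $L$. This matrix represents $Df(\hat x)$ in adapted orthonormal frames.

Multiplying the difference by a fixed cutoff gives a step $G^g$, with $\theta^2/2$ in place of $\theta^2$, such that
$$G^g=\Psi_{\hat y}^{-1}g\Psi_{\hat x}\ \text{ on }\{|z|\le4\},\qquad\|G^g-G^{g'}\|_\infty\le C\,d_{C^0}(g,g').$$
The neighbourhood $\mathcal N$ is now fixed and does not depend on $m$.

Given $g\in\mathcal N$, write $D\cdot a$ for the pull-back of a disc along the letter $a$. Giving $a$ a *kick* $\omega\in B_\delta$ means replacing $D\cdot a$ by $D\cdot a+\omega$. Equivalently, the first step $G$ of $a$ is replaced by $z\mapsto G(z-\omega)$, which is still a step.

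**Words are written in the order of pulling back**, which is opposite to the order of time. Thus $D\cdot ab=(D\cdot a)\cdot b$.

Let $S^{\pm j}$ denote a factor in $[S^{-j},S^j]$. For a word $w$ of $j$ letters with any kicks, Lemmas 2.1(a) and 3.2(2) give
$$|\{t:x((D+t)\cdot w)\in Y\}|=J^j|Y|\,S^{\pm j}.\tag{1}$$

## 4. Random kicks

Put $Q=\lceil e^{(\chi+\beta)m}\rceil$, $\Lambda=QJ\ge e^{\beta m}$ and $R=m^2$. Since $h-\varepsilon>\chi+\beta$, we can choose a letter $a_0$ and pairwise disjoint subsets of $\mathcal A\setminus\{a_0\}$, each with $Q$ elements:
$$\mathcal T,\qquad\mathcal V_{i,j}\ \ (i\le R,\ j\le k_1),\qquad\mathcal W_{i,j}\ \ (i\le R,\ j\le k_2).$$
The elements of
$$U=\mathcal T^{k_0},\qquad V_i=\prod_j\mathcal V_{i,j},\qquad W_i=\prod_j\mathcal W_{i,j}$$
are called *top*, *middle* and *bottom* words. Choose the following kicks independently.

- Each middle or bottom **letter** gets a kick uniformly distributed in $B_\delta$. From now on it always carries this kick.
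- Each top **word** $u$ gets a single kick $\omega_u$, uniformly distributed in $B:=B_{\delta^{k_0}}$, and applied after pulling back along all of $u$. We display this kick explicitly.

The letter $a_0$ has no kick. A *route* is a word $\mathsf r=u\,v\,w\,a_0^\ell$, where $u$, $v$, $w$ are top, middle and bottom words. It acts by
$$D\cdot\mathsf r=(D\cdot u+\omega_u)\cdot v\,w\,a_0^\ell .$$

Fix $g\in\mathcal N$ for the rest of this section. Let $D^x$ be the unique disc of the form $(D_0+t)\cdot a_0^\ell$ with position $x$. By Lemma 2.1(a), (c) and (d),
$$D=D'\cdot a_0^\ell,\quad|x(D)-x|\le3\rho_1\quad\Longrightarrow\quad d(D,D^x)\le C_0\kappa^{\ell m}+6C_0^{\ell m}\rho_1\le\rho_0.\tag{2}$$
For a word $w$ of $j$ letters, applying (1) to $a_0^\ell$ and to $a_0^\ell w$ gives
$$|\{x:x(D^x\cdot w)\in Y\}|=J^j|Y|\,S^{\pm(j+2\ell)}.\tag{3}$$

**Lemma 4.1.** *Let $W$ be one of the sets $V_i$ or $W_i$, and let $j$ be the length of its words. Let $l\in\{0,\ell\}$, and let $Y$ be a ball with $\mathsf M:=\Lambda^jJ^l|Y|\ge1$. For a fixed disc $D$, put*
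$$Z=\#\{w\in W:x(D\cdot wa_0^l)\in Y\}.$$
*Then $\mathbb EZ^2\le AS^k\mathsf M\,\mathbb EZ$.*

*Proof.* Fix $w$, and let $w'$ first differ from $w$ at place $b$. The kick of the letter $w_b'$ occurs neither in $w$ nor elsewhere in $w'$. Condition on all the other kicks. This decides whether $w$ is counted by $Z$. By (1), the conditional probability that $w'$ is counted is at most $(JS)^{j-b+l}|Y|/|B_\delta|$.

There are at most $Q^{j-b+1}$ such words $w'$. Summing over $b$, and adding the term $w'=w$, gives
$$\mathbb EZ^2\le\Big(1+\frac{kS^k\mathsf M}{J|B_\delta|}\Big)\mathbb EZ\le AS^k\mathsf M\,\mathbb EZ.\qquad∎$$

**Proposition 4.2.** *With probability at least $1-2^{-R}$, the middle kicks are such that some $x_*\in B_1$ has the following property. For each disc $D$ with $d(D,D^{x_*})\le2\rho_0$, the probability, over the top and bottom kicks, that no route satisfies*
$$|x(D\cdot\mathsf r)-x_*|\le\rho_1$$
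*is at most $Q^{k_0+k_1}2^{-R}+\exp(-e^m)$.*

*Proof.* **Step 1: the middle kicks.** For a fixed $i\le R$, put
$$Z_u(x,\omega)=\#\{v\in V_i:|x((D^x\cdot u+\omega)\cdot v)|\le2\},$$
$$F_u(x)=\frac1{|B|}\int_{\frac12B}Z_u(x,\omega)\,d\omega,\qquad T_u(x)=\frac1{|B|}\int_BZ_u(x,\omega)^2\,d\omega .$$
By Lemma 2.1(b), $F_u$ and $T_u$ vanish outside $B_1$. Let $\mathsf M=\Lambda^{k_1}|B_2|\ge1$. By (3), for each $\omega\in B$,
$$\int Z_u(x,\omega)\,dx=J^{k_0}\mathsf M\,S^{\pm2k}.$$
Together with Lemma 4.1, this gives
$$\int\sum_{u\in U}F_u\ge2^{-c}\Lambda^{k_0}\mathsf MS^{-2k},\qquad\mathbb E\int\sum_{u\in U}T_u\le A\Lambda^{k_0}\mathsf M^2S^{3k}.$$

By Markov's inequality, with probability at least $1/2$ the integral $\int\sum_uT_u$ is at most twice the last bound. These events are independent for different $i$. So with probability at least $1-2^{-R}$, one of them occurs. Fix such middle kicks and such an $i$.

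By the Cauchy–Schwarz inequality, with the convention $0/0=0$,
$$\int\sum_u\frac{F_u^2}{T_u}\ \ge\ \frac{\big(\int\sum_uF_u\big)^2}{\int\sum_uT_u}\ \ge\ \frac{\Lambda^{k_0}}{2^{2c+1}AS^{7k}}.$$
Hence there is $x_*\in B_1$ with
$$\sum_u\frac{F_u(x_*)^2}{T_u(x_*)}\ge\frac{\Lambda^{k_0}}{AS^{8k}}.\tag{4}$$

**Step 2: the bottom kicks.** Fix $D$ as in the statement. Put $Y=x_*+B_{\rho_1}$ and $\mathsf M'=\Lambda^{k_2}J^\ell|Y|$. The choice of $k_2$ gives $\mathsf M'\ge1$. For $u\in U$ and $v\in V_i$, let
$$E_{u,v}=\{t\in\mathbb R^c:\ x((D\cdot u+t)\cdot vwa_0^\ell)\in Y\text{ for some bottom word }w\}.$$
Fix $i'\le R$, and let $Z(t)$ count the words $w\in W_{i'}$ that satisfy this condition. By (1) and Lemma 4.1,
$$\int Z\,dt=J^{k_1}\mathsf M'S^{\pm k},\qquad\mathbb E\int Z^2\,dt\le AJ^{k_1}\mathsf M'^2S^{2k}.$$
By Markov and Cauchy–Schwarz, with probability at least $1/2$ we have $|\{Z>0\}|\ge J^{k_1}/(2AS^{4k})$. These events are independent for different $i'$. So, outside an event of probability at most $Q^{k_0+k_1}2^{-R}$,
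$$|E_{u,v}|\ge\frac{J^{k_1}}{2AS^{4k}}\qquad\text{for all }u\in U,\ v\in V_i.\tag{5}$$
Fix bottom kicks for which (5) holds.

**Step 3: the top kicks.** Put
$$I_{u,v}=\{t:|x((D^{x_*}\cdot u+t)\cdot v)|\le2\},$$
so that $Z_u(x_*,\cdot)=\sum_v1_{I_{u,v}}$.

If $t\in E_{u,v}$, then $|x((D\cdot u+t)\cdot v)|\le1$ by Lemma 2.1(b). By Lemma 2.1(c), replacing $D$ with $D^{x_*}$ changes this position by at most $2\rho_0C_0^{(k_0+k_1)m}<1$. Thus $E_{u,v}\subset I_{u,v}$. By (1), (5) and Lemma 2.1(a),
$$|E_{u,v}|\ge\eta|I_{u,v}|\quad\text{with }\eta=(AS^{6k})^{-1},\qquad\operatorname{diam}I_{u,v}\le8\lambda_1^{k_1m}\le\tfrac12\delta^{k_0}.$$
In particular, every $I_{u,v}$ that meets $\frac12B$ lies in $B$.

So the function $Z_u'=\sum_v1_{E_{u,v}}$ has mean at least $\eta F_u(x_*)$ on $B$, and mean square at most $T_u(x_*)$. By Cauchy–Schwarz and (4),
$$\sum_u\mathbb P\big(Z_u'(\omega_u)>0\big)\ \ge\ \eta^2\sum_u\frac{F_u(x_*)^2}{T_u(x_*)}\ \ge\ \frac{\Lambda^{k_0}}{A^3S^{20k}}\ \ge\ e^m.$$
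The functions $Z_u'$ do not depend on any top kick, so these events are independent. Each of them provides a route as required. The probability that none occurs is at most $\exp(-e^m)$. ∎

## 5. One choice of kicks for all discs and parameters

Let $(f_\tau)$ be a $C^1$ family in $\mathcal N$. Call a disc $D$ *mature for $g'$* if $|x(D)|\le2$ and $D=D'\cdot w$, computed with $g'$, for some disc $D'$ and some word $w$ of $N$ letters with arbitrary kicks in $B_\delta$.

By Lemma 2.1(a), (b) and (d), a mature disc is within $C_0\kappa^{Nm}\le\rho_2/2$ of $(D_0+t)\cdot w$ for some $t\in B_1$. By Lemma 2.1(c), the latter disc moves by at most $\rho_2/2$ if we change $t$, the kicks and the map (in $C^0$) by $O(e^{-m}C_0^{-Nm}\rho_2)$.

There are at most $e^{hNm}$ words $w$. Discretize $t$, the $N$ kicks and $\tau$ at the scale just indicated. This gives deterministic sets of *test maps* $g\in\{f_\tau\}$ and *test discs*, both of cardinality $e^{O(m)}$, with the following property.

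> For each $\tau$ there are a test map $g$ and a neighbourhood $\mathcal N_\tau\subset\mathcal N$ of $f_\tau$ such that, for $g'\in\mathcal N_\tau$, corresponding steps of $g$ and $g'$ differ by at most $\rho_2$, and every disc mature for $g'$ is within $\rho_2$ of a test disc.

Now $e^{O(m)}\big(2^{-m^2}+\exp(-e^m)\big)\to0$. So we can first fix middle kicks such that Proposition 4.2 supplies a point $x_*(g)$ for every test map $g$. We can then fix the remaining kicks so that, for every test map $g$, every test disc within $2\rho_0$ of $D^{x_*(g)}$ has a route as in that proposition.

Fix $\tau$, its test map $g$, and $x_*=x_*(g)$. For $g'\in\mathcal N_\tau$, let $\mathcal D(g')$ be the set of discs $D$ that are mature for $g'$, have the form $D'\cdot a_0^\ell$ for $g'$, and satisfy $|x(D)-x_*|\le2\rho_1$.

**Proposition 5.1.** *For each $D\in\mathcal D(g')$ there is a route $\mathsf r$ such that, computing with $g'$, we have $|x(D\cdot\mathsf r)-x_*|<2\rho_1$ and $D\cdot\mathsf r\in\mathcal D(g')$.*

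*Proof.* Computing $D'\cdot a_0^\ell$ with $g$ instead of $g'$ moves it by at most $C_0^{\ell m}\rho_2\le\rho_1$. By (2), $D$ is therefore within $\rho_0+\rho_1$ of the disc $D^{x_*}$ defined using $g$.

A test disc within $\rho_2$ of $D$ is then within $2\rho_0$ of $D^{x_*}$. So it has a route $\mathsf r$ for $g$, ending within $\rho_1$ of $x_*$. Apply $\mathsf r$ to $D$ using $g'$. The final position changes by at most $2C_0^{km}\rho_2<\rho_1$. The other conditions defining $\mathcal D(g')$ are immediate. ∎

An *itinerary* consists, in the order of pulling back, of the tail, then $a_0^N$, then finitely or infinitely many routes. A *model orbit* for $g'$ is an orbit $(z_i)$ of the kicked steps along an itinerary, with $|z_i|\le2$ throughout. A disc $D$ is *aimed* for $g'$ if
$$|x(D\cdot\text{tail}\cdot a_0^N)-x_*|<2\rho_1.$$
By Lemma 2.1(c), this condition is open in $(D,g')$. By Lemma 2.1(a), every disc has an aimed translate.

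**Corollary 5.2.** *If $D$ is aimed for $g'\in\mathcal N_\tau$, then some backward-infinite model orbit ends in $D\cap\{|z^s|\le1\}$.*

*Proof.* Apply Proposition 5.1 repeatedly. After any finite number of routes, take the forward orbit of the centre of the last disc. By forward invariance it satisfies $|z^c|\le2$ and $|z^s|\le1$. It ends in $D$, so backward invariance gives $|z^u|\le2$. Pass to a limit of these orbits. ∎

## 6. Realizing the kicks by a diffeomorphism

Extend the family to $\tau\in\mathbb R^n$ by nearest-point projection onto the cube. It remains Lipschitz in $\tau$.

A *kicked word* $w$ is a middle or bottom letter, or a top word. It has $j=1$ or $j=k_0$ letters, respectively, and its kick satisfies $|\omega_w|\le\delta^j$. Its *window* is its chain in the order of time, followed by $q_1,\dots,q_{m'}$. The window has at most $2jm$ steps. Put
$$\mathcal Z_w(b)=\{(\tau,y):\text{the }f_\tau\text{-orbit of }y\text{ is }b\text{-close to the window of }w\}.$$
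By Lemma 3.2(1), the sets $\mathcal Z_w(\sigma/2)$ are pairwise disjoint. They lie in $\mathbb R^n\times B(q_0,\sigma)$, where we use the coordinates $\Psi_{\hat q_0}$.

Put $r_j=(e\Gamma^2)^{-jm}$, so that $\delta^j=r_j^{r+2}$. Since $r_j\Gamma^{2jm}\to0$, the $r_j$-neighbourhood of $\mathcal Z_w(\sigma/4)$ lies in $\mathcal Z_w(\sigma/2)$. Mollification gives a smooth function $\psi_w(\tau,y)$ supported in that neighbourhood, equal to $1$ on the $r_j/3$-neighbourhood, and satisfying $\|\psi_w\|_{C^{r+1}}\le Cr_j^{-r-1}$.

Let $H_\tau$ be the time-one map of the vector field
$$-\sum_w\psi_w(\tau,\cdot)\,\omega_w .$$

If a form is to be preserved, modify this field as follows. The contraction of the form with the constant field $-\omega_w$ equals $d\alpha_w$, where $\alpha_w$ has linear coefficients of size $O(|\omega_w|)$. Replace the $w$-th summand by the field whose contraction with the form is $d(\psi_w\alpha_w)$. This field is divergence-free or Hamiltonian, and equals $-\omega_w$ where $\psi_w$ is locally $1$.

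In all cases the supports are disjoint, so the field has $C^r$ norm at most $Cr_1$, jointly in $(\tau,y)$. Hence $H\to\mathrm{id}$ in $C^r$ as $m\to\infty$. Moreover,
$$H_\tau(y)=y-\omega_w\ \text{ on }\mathcal Z_w(\sigma/4),\qquad H_\tau(y)=y\ \text{ outside }\bigcup_w\mathcal Z_w(\sigma/2).\tag{6}$$

**Lemma 6.1.** *After shrinking $\mathcal N_\tau$, every model orbit for $g'\in\mathcal N_\tau$, read in $M$ through the charts, is an orbit of $g'\circ H_\tau$.*

*Proof.* Let $(y_i)$ be the resulting sequence in $M$. It is $\sigma/10$-close to the itinerary. When a kicked word $w$ starts at time $i$, we have $y_{i+1}=g'(y_i-\omega_w)$. At all other times $y_{i+1}=g'(y_i)$.

The $f_\tau$-orbit of $y_i$ stays $\sigma/10$-close to $y_i,y_{i+1},\dots$ for the following periods, as far as the latter sequence is defined.

- **(i)** For $2m$ steps, because $\delta\Gamma^{2m}\to0$.
- **(ii)** For $(k_0+1)m$ steps, if a top letter starts at time $i$. Indeed, in the order of time, each top word is followed by at least $\ell>k_0$ copies of $a_0$. So the only possible kick in this period is a top kick at time $i$, and $\delta^{k_0}\Gamma^{2k_0m}\to0$.

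Consequently, if $w$ starts at time $i$, then $(\tau,y_i)\in\mathcal Z_w(\sigma/4)$.

Conversely, suppose that $(\tau,y_i)\in\mathcal Z_w(\sigma/2)$. The itinerary at time $i$ is then within $\sigma$ of $q_0$, so $i$ is no later than the start of the tail. By (i), the itinerary on $[i,i+m+m']$ is $\sigma$-close to the beginning of the window of $w$. By Lemma 3.2(4), the time $i+m$ is a junction. By Lemma 3.2(1), the letter on $[i,i+m]$ is the first letter of the window.

If $w$ is a single letter, it therefore starts at time $i$. If $w$ is a top word, (ii) identifies all its $k_0$ letters in the same way. Maximal runs of top letters have length exactly $k_0$, so again $w$ starts at time $i$. The lemma now follows from (6). ∎

**Proof of Proposition 3.1.** Fix $\tau$, and choose $t$ such that $D_0+t$ is aimed for $f_\tau$. By Lemma 2.1(b), $|t|\le1$.

Consider an embedded disc that is $C^1$-close to $\Psi_{\hat p}\big((D_0+t)\cap\{|z^s|\le2\}\big)$. It contains a $\theta$-Lipschitz graph over $\{|z^s|\le1\}$. Extending that graph by radial retraction gives a model disc close to $D_0+t$.

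If $\tilde g$ is $C^1$-close to $f_\tau\circ H_\tau$, then $g'=\tilde g\circ H_\tau^{-1}$ is close to $f_\tau$, and this model disc is aimed for $g'$. By Corollary 5.2 and Lemma 6.1, the embedded disc contains a point with a backward $\tilde g$-orbit in $\Omega$. So $K_{f_\tau\circ H_\tau}$ is a $c$-blender. ∎

This completes the proof of Theorem 1(a).

## 7. Negative pressure: proof of Theorem 1(b)

It suffices to treat $f$ itself. A *tube* of radius $\rho$ is a set
$$\{z:|z^u|\le1,\ |z^{cs}-\gamma(z^u)|\le\rho\},$$
where $\gamma:\mathbb R^{d_u}\to\mathbb R^{c+s}$ is $\theta$-Lipschitz.

A step maps the graph of $\gamma$ onto another such graph. It maps a $cs$-displacement $\Delta$ from the first graph to a displacement from the second that is within $2\theta^2|\Delta|$ of $(L^c\Delta^c,L^s\Delta^s)$.

Let $b$ be the smallest singular value of $L^c$. Then $\|L^s\|\le b$, and $2\theta^2\le b$ for small $\theta$. Hence the part of the image of a tube that lies in $\{|z^u|\le1\}$ is covered by at most $C_1|\det L^c|\,b^{-c}$ tubes of radius $b\rho$. The constant $C_1$ depends only on $d$.

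The unit box is a tube. By induction, the endpoints of the orbits that stay in the unit box along $\mathbf G=(G_1,\dots,G_n)$ are covered by at most $C_1^nJ(\mathbf G)\rho^{-c}$ tubes of some radius $\rho\le\lambda^n$. Each of these tubes is covered by $C\rho^{-d_u}$ sets of diameter at most $C\rho$. For the resulting cover,
$$\sum\operatorname{diam}^{\,d-s}\le C\,C_1^nJ(\mathbf G).\tag{7}$$

Choose an integer $T\ge1$ with $TP(f)+\log C_1<0$, and take the charts of §3.3 for $f^T$. Let $\varepsilon_2$ be small compared with the charts. Let $W$ be the set of points having a backward orbit that is $\varepsilon_2$-close to a backward orbit in $K$.

Take a maximal $(n+1,\varepsilon_2)$-separated set for $\hat f^T$. Every point of $W$ is an endpoint as above, along the orbit of some member of this set. By the variational principle, the sum of $J(\mathbf G)$ over the set is at most $e^{n(TP(f)+o(1))}$. So (7) gives $\mathcal H^{d-s}(W)=0$. By shadowing, $W^u_{loc}(K)\subset\bigcup_{j\ge0}f^j(W)$, so $W^u_{loc}(K)$ is null as well.

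Finally, an embedded $s$-disc $D$ lies in a $C^1$ chart, and is covered by $O(\rho^{-s})$ balls of radius $\rho$. In that chart, $W^u_{loc}(K)\times D$ therefore has zero $\mathcal H^d$-measure. The difference set $W^u_{loc}(K)-D$ is then Lebesgue null. So arbitrarily small translates of $D$ miss $W^u_{loc}(K)$. ∎

## 8. Symbolic skew products: proof of Theorem 3

We recall the setting of [BKR]. The full shift $\Sigma$ carries the metric $d(\xi,\xi')=\nu^{\min\{|i|:\,\xi_i\ne\xi_i'\}}$. A skew product in $\mathcal S^{r,\alpha}$ has $C^r$ fibre maps that are $(\lambda_-,\lambda_+)$-Lipschitz on $\overline{\mathsf D}$ and that, together with their inverses, depend locally $\alpha$-Hölder continuously on $\xi$. The distance is the uniform $C^r$ distance of the fibre maps plus the difference of the Hölder constants.

The maximal invariant set in $\Sigma\times\overline{\mathsf D}$ coincides with its own local strong unstable set. It is a *symbolic $cs$-blender-horseshoe* if there is a nonempty open set $\mathsf B$ with the following property. For all small $\mathcal S^{0,\alpha}$-perturbations, the maximal invariant set meets the graph of every $\mathsf B$-valued function on a local stable set of the shift that has small enough $\alpha$-Hölder constant.

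**A smooth model.** Take disjoint closed intervals $I_i\subset(0,1)$, one for each symbol, and a map $E$ sending each $I_i$ affinely onto $[0,1]$ with slope at least $1/\nu$. Put $f(t,x)=(E(t),\phi_i(x))$ near $I_i\times\overline{\mathsf D}$. This map has a basic set with $s=0$, vertical $E^c$, and the same central pressure as $\Phi$.

If $P<0$, Theorem 1(b) shows that the attractor of the $\phi_i$ is Lebesgue null. So for every $\mathsf B$, some constant graph misses the maximal invariant set.

Now let $P>0$, and run §§3–6 for the single map $f$. Take $p$ with code $\dots111\dots$ and $q_0$ with code $\dots11211\dots$, the symbol $2$ being at time $0$. Use charts that are rescaled translations, and cut off each factor separately, so that the steps are product maps.

Then $H(t,x)=(t,H_t(x))$, and $H$ is the identity over $I_1$. Let $t(\xi)$ be the point with $E$-itinerary $\xi_0\xi_1\dots$, and put
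$$\psi_\xi=\phi_{\xi_0}\circ H_{t(\xi)}.$$
Since $t(\xi)$ is Lipschitz in $\xi$, the resulting skew product $\Psi$ tends to $\Phi$ in $\mathcal S^{1,\alpha}$ as $m\to\infty$. Its fibre maps depend only on the future of $\xi$.

**Recurrence for $\Psi$.** Let $Y$ be the fibre ball corresponding to $x_*+B_{2\rho_1}$. Choose $T$ so that $t(1^T\zeta)$ lies in the unit box at $p$ for every future $\zeta$. Let $\mathcal C$ be the set of futures that spell a finite itinerary, in the order of time, followed by some $1^T\zeta$.

The steps are products, so the position of a pulled-back disc depends only on the position of the original disc. Every position in $x_*+B_{2\rho_1}$ is attained in $\mathcal D(f)$. Proposition 5.1, Lemma 6.1 and compactness of $Y$ therefore give a margin $b>0$ with the following properties.

1. For each future in $\mathcal C$ and each $x\in Y$, pulling back along some route gives a future in $\mathcal C$ and a point of $Y$ at distance at least $b$ from $\partial Y$.
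2. There is a nonempty open set $\mathsf B$ such that the same conclusion holds for **every** future and every $x\in\mathsf B$, on pulling back along $1^T$, the tail and $a_0^N$.

For (2), let $\mathsf B$ be the forward image of the interior of $x_*+B_{\rho_1}$ along this word. No kick acts along it, so $\mathsf B$ does not depend on the future. In both cases the intermediate points stay in a fixed compact subset of $\mathsf D$.

**Robustness.** Let $\Psi'$ be $\varepsilon'$-close to $\Psi$ in $\mathcal S^{0,\alpha}$, with Hölder constant at most $C$. Consider the graph of a $\mathsf B$-valued function with Hölder constant $C'$ over a local stable set.

Suppose that $n$ past symbols have been chosen, and that over this cylinder the first $n$ backward iterates of the graph stay in $\overline{\mathsf D}$. For two sequences in the cylinder, the fibre maps of $\Psi'$ at time $-n+i-1$, $1\le i\le n$, differ by at most $\min\{2\varepsilon',C\nu^{\alpha i}\}$. The first bound holds because the corresponding fibre maps of $\Psi$ coincide.

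By the lower Lipschitz bound, the fibre coordinate at time $-n$ oscillates over the cylinder by at most
$$C'(\nu^\alpha/\lambda_-)^n+\sum_{i\ge1}\lambda_-^{-i}\min\{2\varepsilon',C\nu^{\alpha i}\}.$$
This tends to $0$ with $C'$ and $\varepsilon'$, uniformly in $n$.

Start with the word in (2), and then apply (1) repeatedly to one point over the current cylinder. The words have bounded length and the margin $b$ is fixed. So, for small $C'$ and $\varepsilon'$, all points over the next cylinder stay in $\mathsf D$ and return to $Y$. The nested cylinders determine a point of the graph whose backward orbit stays in $\Sigma\times\overline{\mathsf D}$. This point belongs to the maximal invariant set. ∎

## 9. Cycles: proof of Theorem 4

It suffices to approximate in $C^r$ for each finite $r$ allowed by the regularity of $f$.

**Step 1: general position.** We make three standard small local perturbations, supported away from $K\cup K'$.

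- A rotation makes an intersection of $W^s(K)$ and $W^u(K')$ transverse. This is possible because the dimensions of the leaves add up to $d+c$. This intersection is then robust.
- A translation near the other connection produces a point $\zeta\in W^u(p)\cap W^s(K')$, with $p\in K$ periodic. This uses density of periodic points and continuity of unstable manifolds.
- A rotation makes the $s$-dimensional stable leaf through $\zeta$ transverse to the invariant extension of $E^u\oplus E^c$ along $W^u(p)$.

Call the result $f$ again, and choose $\Omega$ now. The pressure is unchanged.

**Step 2: aiming.** Run §§3–6 for the single map $f$ and this $p$, obtaining $H_m\to\mathrm{id}$. Take the charts so small that the local strong stable manifold of $p$ has slope less than $\theta/2$.

By the inclination lemma, backward iterates of the leaf through $\zeta$ accumulate on this manifold in $C^1$. Replace $\zeta$ by a distant backward iterate. In the chart $\Psi_{\hat p}$, its leaf then contains a graph over $\{|z^s|\le2\}$ of slope less than $\theta$. This graph passes through $\zeta$, which is close to the origin. It defines a model disc $D$.

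Let $D_m\to D$ be the discs given by the continuation of this piece of leaf for $f\circ H_m$. Choose $t_m$ so that $D_m+t_m$ is aimed for $f$. The $t_m$ are bounded, by Lemma 2.1(b).

We claim that $t_m\to0$, and that the points given by Corollary 5.2 tend to $\zeta$. The second assertion allows any discs at distance $o(1)$ from $D_m+t_m$ and any maps tending to $f$, provided the corollary applies to them.

Let $(t,\zeta')$ be a limit of these translations and points, so that $\zeta'\in D+t$. The periodic part of the tail has length tending to infinity. Hence both $\zeta$ and $\zeta'$ have bounded backward orbits under the steps of $f$ along $\mathcal O$. But $\zeta-\zeta'$ is in the $s$-cone, which is expanded backwards. So $\zeta'=\zeta$ and $t=0$, proving the claim.

**Step 3: moving the stable leaf.** The point $\zeta$ is non-periodic and lies outside $K\cup K'$. Forward orbits from the chosen piece of leaf converge uniformly to $K'$, and backward orbits in $\Omega$ converge uniformly to $K$. So there is a small ball $\mathsf U$ about $\zeta$ such that, for all maps near $f$:

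- forward orbits starting in $\mathsf U$ on the continued piece of leaf never return to $\overline{\mathsf U}$;
- backward orbits in $\Omega$ starting in $\mathsf U$ never return to $\overline{\mathsf U}$.

Let $T_m\to\mathrm{id}$ be smooth diffeomorphisms supported in $\mathsf U$ and equal to translation by $t_m$ on a fixed smaller ball about $\zeta$. Put
$$g_m=f\circ H_m\circ T_m^{-1}.$$
Then $g_m\to f$ in $C^r$. By the first property of $\mathsf U$, the stable set of $K'_{g_m}$ contains the part of $D_m+t_m$ in a fixed neighbourhood of $\zeta$.

Fix a large $m$, and let $\tilde g$ be sufficiently $C^1$-close to $g_m$. The continuation of that piece of stable manifold extends, using a cutoff, to a disc close to $D_m+t_m$. Also, $\tilde g\circ T_m$ is close to $f\circ H_m$.

By Corollary 5.2, Lemma 6.1 and Step 2, the continued piece contains a point $y\in\mathsf U$ with a backward $(\tilde g\circ T_m)$-orbit in $\Omega$. This orbit never returns to $\mathsf U$, so it is also a backward $\tilde g$-orbit. Therefore
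$$y\in W^u(K_{\tilde g})\cap W^s(K'_{\tilde g}).$$
Together with the transverse intersection from Step 1, this shows that $g_m$ has a $C^1$-robust cycle. ∎
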